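\documentclass[11pt,reqno]{amsart}
\usepackage{amsmath,amssymb,esint}
\usepackage[margin=2.2cm]{geometry}
\usepackage{hyperref}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\numberwithin{equation}{section}
\newcommand{\T}{\mathbb T}
\newcommand{\rr}{\mathbb R}
\newcommand{\ee}{\mathbb E}
\newcommand{\Sm}{\mathbb S}
\newcommand{\EE}{\mathcal E}
\newcommand{\UU}{\mathcal U}
\newcommand{\FF}{\mathcal F}
\newcommand{\DD}{\mathcal D}
\newcommand{\LL}{\mathcal L}
\newcommand{\HH}{\mathbf H}
\newcommand{\m}{\mathsf m}
\newcommand{\g}{\mathsf g}
\newcommand{\MM}{\mathsf M}
\newcommand{\vep}{\varepsilon}
\newcommand{\one}{\mathbf 1}
\DeclareMathOperator{\Ent}{Ent}
\DeclareMathOperator{\Var}{Var}
\DeclareMathOperator{\osc}{osc}
\DeclareMathOperator{\dv}{div}
\newcommand{\step}[1]{\smallskip\noindent\textbf{#1}}

\begin{document}

\title[The optimal log-Sobolev constant of Coulomb and Riesz gases]{The optimal log-Sobolev constant of mean-field Coulomb and Riesz gases on the torus}
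\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Consider $N$ particles on the unit torus $\T^d$, $d\ge2$, with a repulsive logarithmic or Riesz interaction of exponent $0\le s<d$ in the mean-field scaling. We prove that, for every value of the charge, the optimal log-Sobolev constant of the Gibbs measure converges as $N\to\infty$ to $1/(4\pi^2)$, the constant of free particles. The optimal Poincar\'e, Talagrand and transport-information constants have the same limit. This covers the Coulomb gas in every dimension $d\ge2$, as well as the super-Coulomb range. The proof combines a tensorization of the entropy with constant $1+o(1)$, Hardy inequalities for collective motions of crowded particles, and a regularity argument for the limiting densities.
\end{abstract}
\maketitle

\section{Introduction}

\subsection{Notation and functional inequalities}
Let $\T^n=\rr^n/\mathbb Z^n$, and write $|x|$ for the distance from $x$ to the origin. Given a probability measure $\mu$ with a density on $\T^n$, put $\EE[f]=\int|\nabla f|^2d\mu$ and $\|f\|^2=\int f^2d\mu$. We denote by $C_{\rm LS}(\mu)$ and $C_P(\mu)$ the smallest constants in
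\[
\Ent_\mu(f^2):=\int f^2\log\frac{f^2}{\|f\|^2}\,d\mu\le2C_{\rm LS}\,\EE[f],\qquad \Var_\mu(f)\le C_P\,\EE[f].
\]
For a probability measure $\nu=f^2\mu$, the relative entropy is $H(\nu|\mu)=\Ent_\mu(f^2)$. The smallest constants in $W_2^2(\nu,\mu)\le2C_{W_2H}H(\nu|\mu)$ and $W_2^2(\nu,\mu)\le4C_{W_2I}^2\,\EE[f]$ both lie between $C_P$ and $C_{\rm LS}$, see \cite{OV,BoGL,GLWY}. For the Lebesgue measure on $\T^n$, all four constants equal
\[
C_0:=\frac1{4\pi^2}.
\]
We refer to \cite[Chapter 5]{BGL} for this value, for the Holley-Stroock perturbation principle, and for Rothaus' inequality $\Ent_\mu(f^2)\le\Ent_\mu((f-\mu(f))^2)+2\Var_\mu(f)$.

\subsection{Coulomb and Riesz gases on the torus}
Let $d\ge2$ and $0\le s<d$. Set $\g(x)=|x|^{-s}$ if $s>0$, and $\g(x)=-\log|x|$ if $s=0$. With $\mathsf p_t$ the heat kernel of $\T^d$, the periodic Riesz kernel is
\begin{equation}\label{eq:W}
W=c_{d,s}\int_0^\infty(\mathsf p_t-1)\,t^{\frac{d-s}2-1}dt,
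\end{equation}
normalized so that $W-\g$ is smooth on $\{|x|<\frac12\}$. Thus $\hat W(0)=0$, and $\hat W(k)$ is a positive constant times $|k|^{s-d}$ for $k\ne0$. The Coulomb case is $s=d-2$. Given a charge $\Gamma>0$ and $N\ge2$, the gas is the probability measure
\[
\mu_N=\frac1{Z_N}e^{-\HH}dx\quad\text{on }(\T^d)^N,\qquad \HH(x)=\kappa\sum_{i<j}W(x^i-x^j),\qquad\kappa=\frac\Gamma{N-1}.
\]
We write $\mu=\mu_N$ and $w=\kappa(W-\min W)\ge0$. The empirical measure of a configuration $x$ is $\rho_x$, and $n(A)$ is its number of particles in $A$. Constants $c,C>0$ depend on $d,s,\Gamma$. Errors $o(\cdot)$ refer to $N\to\infty$ and are uniform in the function and in the configuration. We fix a smooth radial cutoff $\zeta$ with $\one_{B(0,1)}\le\zeta\le\one_{B(0,2)}$.

Let $H^1(\mu)$ consist of the functions in $L^2(\mu)$ whose weak gradient, off the collision set, is in $L^2(\mu)$. A \emph{test function} is a nonnegative Lipschitz function that vanishes near the collision set. This set has codimension $d\ge2$ and $\mu$ has a bounded density, so truncation and logarithmic cutoffs reduce our inequalities to test functions. These may be taken smooth when convenient.

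Cutting the integral \eqref{eq:W} at a small time bounds $W$ from below by a smooth positive definite kernel minus an arbitrarily small constant. Together with Jensen's inequality, this gives
\begin{equation}\label{eq:stab}
\HH\ge-o(N),\qquad0\le\log Z_N\le o(N).
\end{equation}

\subsection{Objectives: from a uniform constant to the optimal one}
Guillin, Liu, Nectoux and Wu \cite[Theorem 1.2]{GLNW} proved that $\sup_NC_{\rm LS}(\mu_N)<\infty$ for the Coulomb gas on $\T^3$, under a smallness condition that holds for $\Gamma\le0.84$. They also treated $(d,s)=(2,0)$, and $d=3$ with $0<s\le1$, at small charge. Their bound is at least $3/2$ however small $\Gamma$ is, whereas $C_0\approx0.025$. We determine the true asymptotic value of the constant, with no restriction on $\Gamma$ or $s$.

Three features of the problem call for a different method. First, removing a defect of order one by Rothaus' inequality loses a constant. Second, the partition function is unbounded when $s\ge d/2$ \cite{DGR2}. Third, for $s>d-2$, frozen particles spread over a small sphere create a deep potential well at its center. One therefore cannot rely on one-particle inequalities that are uniform in the positions of the other particles.

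\subsection{Main results}

\begin{thm}\label{T:main}
Let $d\ge2$, $0\le s<d$ and $\Gamma>0$. Then $C_0<C_P(\mu_N)\le C_{\rm LS}(\mu_N)<\infty$ for every $N\ge2$, and
\[
\lim_{N\to\infty}C_{\rm LS}(\mu_N)=\frac1{4\pi^2}.
\]
Hence the optimal Poincar\'e, $W_2H$ and $W_2I$ constants of $\mu_N$ converge to $1/(4\pi^2)$ as well.
\end{thm}

The inequalities hold on all of $H^1(\mu_N)$, with no symmetry assumption. In dynamical terms, the Langevin diffusion of the gas dissipates relative entropy at the rate $8\pi^2-o(1)$, whatever the charge. Our proof uses compactness and gives no rate of convergence in $N$, while the Poincar\'e and $W_2I$ bounds of \cite{GLNW} are explicit for each $N$.

One ingredient is a tensorization of the entropy with no defect and an asymptotically optimal constant. Let $\mu_i(\cdot|x^{-i})$ be the law of $x^i$ given the other particles.

\begin{thm}\label{T:AT}
Under the same assumptions, for $N$ large and every bounded measurable $f$,
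\[
\Ent_\mu(f^2)\le(1+o(1))\sum_{i=1}^N\int\Ent_{\mu_i(\cdot|x^{-i})}(f^2)\,d\mu .
\]
\end{thm}

\subsection{Related literature}
For regular mean-field interactions, uniform log-Sobolev inequalities are proved in \cite{GLWZ,Wang}, among others. The problem of identifying the limit of the constant was raised in \cite{DGPS}. It was solved by Delgadino, Gvalani and Rosenzweig \cite{DGR1} for semiconvex, hence Lipschitz, potentials on the torus. Their limit is a variational quotient over mixtures of densities driven by a common force, and the corresponding rate is $4\pi^2$ for the repulsive cosine interaction. This is the closest result to Theorem~\ref{T:main}, but its hypotheses exclude every kernel considered here. The same mixtures appear in our Section~\ref{S:macro}.

For singular interactions, the earlier results at this temperature scale that we know of give uniform bounds without identifying a limit. Besides \cite{GLNW}, which uses the partition bound of Wang and Zhao \cite{WZ}, Becker and Menegaki \cite{BM} obtained a spectral gap for confined Coulomb gases at weak coupling. Rosenzweig \cite{Ros} proved a uniform log-Sobolev inequality for the planar Coulomb gas at every temperature. He also announces there joint work with Delgadino and Gvalani on such inequalities for a range of periodic gases, including the Coulomb gases on $\T^2$ and $\T^3$.

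Several of our tools have known origins. Section~\ref{S:AT} builds on Oppenheim's trickle-down identity \cite{Opp} and on the local-to-global method for entropy \cite{CLV}. In Section~\ref{S:Hardy}, testing a positive stress against a monotone transport map is an idea from Serre's compensated integrability \cite{Serre}. The dissipation of Riesz energies by rough incompressible fields comes from the Kraichnan model \cite{GGM}. Lemma~\ref{L:mono} is a monotonicity formula for the stress-energy tensor of \cite{Due,Ser}. The comparison with the free measure in \eqref{eq:free} is the one used in \cite{Ros,GLNW}.

\subsection{Organization of the paper}
Theorem~\ref{T:AT} is proved in Section~\ref{S:AT}. Section~\ref{S:Hardy} shows that crowded configurations cost Dirichlet energy. Section~\ref{S:one} deduces the sharp inequality with a defect $o(1)$ when $\rho_x$ is almost uniform. Section~\ref{S:macro} proves it for all functions with a defect $o(N)$. Section~\ref{S:end} joins the two regimes and removes the defect.

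\section{Tensorization of the entropy without loss}\label{S:AT}

We first bound pair correlations under arbitrary pinnings, and then reveal the particles one at a time.

\subsection{Pair correlations with pinned particles}
Pin $N-m$ particles at the points of a set $S$, where $2\le m\le N$. The other particles have one-point density $\rho^S$ and two-point density $\rho^S(x)\rho^S(y)(1+K^S(x,y))$. Kernels are viewed, and composed, as operators on $L^2(\rho^S)$. Thus $K^S$ is symmetric and $K^S1=0$.

\begin{prop}\label{P:K}
For $N$ large and uniformly in $S$, one has $-C/N\le K^S\le o(1/N)$ in the sense of operators, and $K^S(x,y)\le C/N$ pointwise.
\end{prop}

\begin{proof}
\step{Step 0. Rough bounds and a recursion.}
Define $J^S$ by $1+K^S=e^{-w(x-y)}(1+J^S)$. Let $Z_j(S)$ be the partition function of $j\le N$ particles with interaction $w$ in the field $V_S=\sum_{z\in S}w(\cdot-z)$. Since $w\ge0$ and $N\int w\le C$, Jensen's inequality gives $c\le Z_j(S)/Z_{j-1}(S)\le1$. Hence all one-point densities are bounded, and Jensen's inequality again gives $c\le Z_j(S+x)/Z_j(S)\le1$. It follows that
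\[
c\le\rho^Se^{V_S}\le C,\qquad c\le1+J^S\le C.
\]
Any two rows of the Markov kernel $(1+K^S)\rho^S$ therefore overlap by at least $c$. So $K=K^S$ has norm at most $1-c$ on centered functions, in $L^1(\rho^S)$ and in $L^2(\rho^S)$.

For a family of kernels $A^{S+z}$, put
\[
\bar A(x,y)=\int(1+K(x,z))(1+K(y,z))\,A^{S+z}(x,y)\,\rho^S(z)\,dz .
\]
Since $\rho^{S+z}=(1+K(\cdot,z))\rho^S$, conditioning on a third particle gives, for $m\ge3$,
\begin{equation}\label{eq:rec}
K=\bar K+K^2,\qquad J=\bar J+K^2 .
\end{equation}

\step{Step 1. Operator bounds.}
If $m=2$, the law of the pair is proportional to $e^{-w(x-y)}\pi(dx)\pi(dy)$, where $\pi\propto e^{-V_S}$ has a bounded density. Hence $|J|\le C/N$ and $|K|\le w+C/N$, so $\|K\|\le C/N$. Moreover $\|e^{-w}-1+w\|_{L^1}=o(1/N)$ by dominated convergence, and $w$ is positive definite. The quadratic form of the kernel $1+K$ is thus at most $o(1/N)\|u\|^2$ on the hyperplane $\{\pi(u)=0\}$. The min-max principle gives $K\le o(1/N)$.

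If $m\ge3$, then $\langle u,\bar Ku\rangle$ is the $\rho^S$-average of $\langle u,K^{S+z}u\rangle_{\rho^{S+z}}$. So bounds $-a\le K^{S+z}\le b$, with $a,b\ge0$, pass to $\bar K$. By \eqref{eq:rec}, $K\ge-a$, and the top $\lambda\in[0,1-c]$ of the spectrum of $K$ satisfies $\lambda-\lambda^2\le b$. Thus $\lambda\le b+b^2/c^2$. Starting from $b=o(1/N)$, $N$ iterations at most double $b$.

\step{Step 2. Row bounds.}
Put $[A]_p=\sup_x\|A(x,\cdot)\|_{L^p(\rho^S)}$, so that $[AB]_p\le[A]_1[B]_p$ and $[AB]_2\le[A]_2\|B\|$. We construct, by induction on $m$, decompositions $K=K'+K''$ with
\[
N[K']_1\le a_m\le\tfrac12,\qquad N[K'']_2\le b_m\le b_*,
\]
where $b_*$ does not depend on $N$. For $m=2$, let $K'$ be the restriction of $K$ to a small fixed neighborhood of the diagonal, so that $a_2=\frac18$ and $b_2\le C$.

In the induction step, $[\bar K']_1\le a_{m-1}/N$, and the Cauchy-Schwarz inequality gives
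\[
[\bar K'']_2^2\le(1+\sup K^2)\,b_{m-1}^2/N^2 .
\]
By Step 0 and \eqref{eq:rec}, $[K]_1\le C[\bar K]_1\le C(1+b_*)/N$. Hence $[K]_2^2\le C[K]_1=o(1)$. From $K^2=\bar K'K+\bar K''K+K^3$ we get $\sup|K^2|\le C/N$, with $C$ independent of $b_*$ once $N$ is large. Now set
\[
K'=\bar K'+\bar K'\bar K'+\bar KK^2+K^3,\qquad K''=\bar K''+\bar K'\bar K''+\bar K''\bar K .
\]
These add up to $K$, and Step 1 allows us to take
\[
a_m=a_{m-1}+a_{m-1}^2/N+o(1/N),\qquad b_m=(1+C/N)\,b_{m-1}.
\]
The induction closes with $b_*=e^Cb_2$. Therefore $[K]_1\le C/N$. Since $|J|\le|K|+Cw$, also $[J]_1\le C/N$.

\step{Step 3. Pointwise bound.}
Let $\omega(x)=|x|^{-s'}$ with $s'=\max(s/2,2s-d)$. Then $w*w\le C\omega/N^2$ and $w*\omega\le C\omega/N$. Let $\beta_m<\infty$ be the supremum of $N|J^S(x,y)|/\omega(x-y)$ at level $m$. We have $|K|\le w+|J|$, and any point is at distance at least $|x-y|/2$ from $x$ or from $y$. With Step 2, this gives
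\[
|K^2(x,y)|\le C(1+\beta_m)\,\omega(x-y)/N^2 .
\]
By \eqref{eq:rec}, $|J^S|\le\sup_z|J^{S+z}|+C|K^2|$. Hence $\beta_m\le\beta_{m-1}+C(1+\beta_m)/N$, and $\beta_m\le C$. Finally, $1+K\le\exp(-w+C\omega/N)\le e^{C/N}$, because $\omega$ is negligible compared with $W$ at the origin.
\end{proof}

\subsection{Proof of Theorem \ref{T:AT}}
Let $\nu=f^2\mu$ be a probability measure. Let $h_j$ be the relative entropy of the marginals of $\nu$ and $\mu$ on $j$ coordinates, averaged over the choice of these coordinates, and let $d_j=h_{j+1}-h_j\ge0$. By the chain rule, $\Ent_\mu(f^2)=\sum_{j<N}d_j$, and the sum on the right-hand side of the theorem is $Nd_{N-1}$.

Condition on $j=N-m$ coordinates. For a free index $i$, let $f_i\rho^S$ be the conditional law of $x^i$ under $\nu$, and $H_i$ its entropy relative to $\rho^S$. By the variational formula, the conditional relative entropy of a pair $(x^i,x^l)$ is at least
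\[
H_i+H_l-\log(1+\langle f_i,Kf_l\rangle)\ge H_i+H_l-\langle f_i,Kf_l\rangle .
\]
Fix $M\ge9$ and write $f_i=1+u_i+v_i$, with $v_i=(f_i-1)\one_{f_i>M}$. Elementary bounds on $t\log t-t+1$ give $\|u_i\|_2^2\le2MH_i$ and $\|v_i\|_1\le2H_i/\log M$. As $0\le1+u_i\le f_i$ and $v_i\ge0$, the pointwise bound of Proposition~\ref{P:K} yields
\[
\langle f_i,Kf_l\rangle\le\langle u_i,Ku_l\rangle+\frac{C(H_i+H_l)}{N\log M}.
\]
The operator bounds give $\sum_{i\ne l}\langle u_i,Ku_l\rangle\le(m\,o(1/N)+C/N)\sum_i\|u_i\|_2^2$. Averaging over pairs and over the conditioning, we obtain $d_j+d_{j+1}\ge(2-\vep_j)d_j$, where
\[
\vep_j=M\,o(1/N)+\frac{CM}{N(N-j)}+\frac C{N\log M}.
\]
Since $\sum_j\vep_j\le o(1)+C/\log M$, we get $d_{N-1}\ge(1-o(1)-C/\log M)\,d_j$ for all $j$. As $M$ is arbitrary, the theorem follows.\qed

\section{Hardy inequalities for crowded configurations}\label{S:Hardy}

We first control an energy that is slightly more singular than $\HH$, and then the number of overcrowded cubes. Let $q=\lfloor s\rfloor+1\le d$, and fix $\vep\in(0,\frac14)$ such that
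\[
s+2\vep<d,\qquad q-1<\sigma:=s+\vep<q(1-\vep).
\]
For $A\subset\T^d$, put
\[
\UU(A)=\kappa\sum_{i\ne j,\ x^i,x^j\in A}|x^i-x^j|^{-\sigma},\qquad\EE_A[f]=\int\sum_i\one_A(x^i)|\nabla_if|^2d\mu .
\]
We use two integrations by parts. For a vector field $X$ and a divergence-free vector field $Y$ on $(\T^d)^N$,
\begin{align}
\int f^2(\dv X-X\cdot\nabla\HH)\,d\mu&=-2\int fX\cdot\nabla f\,d\mu,\label{eq:ibp1}\\
-\tfrac12\int f^2\,Y^2\HH\,d\mu&\le\int(Yf)^2d\mu.\label{eq:ibp2}
\end{align}
In the second line $Y$ acts as a derivation. To prove it, write $f=Ge^{\HH/2}$, expand the square and keep only the cross term.

\subsection{A local energy estimate}

\begin{lem}\label{L:energy}
Let $B$ be a ball of radius $t\le\frac1{100}$, and let $n_*\ge1$. Suppose that $n(\lambda B)\le n_*\lambda^\sigma$ for all $\lambda\ge1$ on the support of the test function $f$. Then, for every $N\ge2$ and $\delta\in(0,1)$,
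\[
t^\vep\int f^2\UU(B)\,d\mu\le C_\delta t^2\EE_{10B}[f]+\int f^2\big(\delta t^\vep\UU(10B)+\delta n_*+C_\delta\kappa t^{-s}n_*^2\big)d\mu .
\]
\end{lem}

\begin{proof}
Rescale so that $B=B(0,1)$, replacing $\kappa$ by $\kappa t^{-s}$ and $W$ by $t^sW(t\,\cdot)$. No constant below depends on the new $\kappa$. For $l=1,2$ we have $|\nabla^lW|\le C|x|^{-s-l}$, and $|\nabla^l(W-\g)|\le C$ on $\{|x|\le20\}$. Since $\sigma<s+1$,
\begin{equation}\label{eq:far}
\sum_{x^j\notin10B}|x-x^j|^{-s-1}\le Cn_*\qquad(x\in7B).
\end{equation}
We construct $G,G'\ge0$ such that
\begin{align}
\int f^2(G+G')\,d\mu&\le C\EE_{10B}[f]+C\int f^2\big(\UU(10B)+n_*+\kappa n_*^2\big)d\mu,\label{eq:G1}\\
\UU(B)&\le\delta\big(G+G'+\UU(10B)\big)+C_\delta\kappa n_*^2\qquad\text{for all }\delta>0.\label{eq:G2}
\end{align}
The lemma follows from these two bounds.

\step{Step 1. A monotone field.}
Take $\varphi\in C_c^\infty(3B)$ with $\varphi(u)=3-|u|^2/2$ on $2B$. Define
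\[
\Psi(x)=\max_\lambda\sum_jh_j(x^j),\qquad h_j=\varphi*\lambda_j,
\]
the maximum being over densities $\lambda_j\ge0$ on $B$ with $\int\lambda_j\le1$ and $\sum_j\lambda_j\le10^\sigma n_*/|B|$. The function $\Psi$ is a supremum of equi-Lipschitz functions with Laplacian at least $-Cn_*$. Hence $\Delta\Psi\ge-Cn_*$ as a distribution. Almost everywhere, $v_j:=\nabla_j\Psi=\nabla h_j(x^j)$ for an optimal $\lambda$. These vectors are bounded, and they vanish if $x^j\notin4B$, in which case we may take $\lambda_j=0$. Exchanging $\lambda_j$ and $\lambda_l$ cannot increase the sum, and $|\nabla^2h_j|\le C$. Therefore
\[
(v_j-v_l)\cdot(x^j-x^l)\ge-C|x^j-x^l|^2 .
\]
If $x^j\in B$, then $\int\lambda_j=1$, since otherwise spare capacity could be used. In that case $v_j=b_j-x^j$, where $b_j$ is the barycenter of $\lambda_j$. By the same exchange, every term of
\[
G=\kappa\sum_{j\ne l,\ x^j,x^l\in B}\frac{(b_j-b_l)\cdot(x^j-x^l)}{|x^j-x^l|^{s+2}}
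\]
is nonnegative. With \eqref{eq:far}, we get $-\nabla\Psi\cdot\nabla\HH\ge cG-C\UU(10B)-C\kappa n_*^2$. Now \eqref{eq:ibp1} with $X=\nabla\Psi$ gives \eqref{eq:G1} for $G$.

\step{Step 2. What $G$ controls.}
Let $\varrho_j$ be the distance from $x^j$ to the nearest other particle. We show that
\begin{equation}\label{eq:G3}
\UU(B)\le\delta G+C\kappa\sum_{x^j\in B}\varrho_j^{-\sigma}+C_\delta\kappa n_*^2 .
\end{equation}
For a cube $Q$ of side $\ell\le1$ in a translated dyadic grid, let $n=n_Q=n(Q\cap B)$ and $e_Q=\kappa n(n-1)\ell^{-\sigma}$. After averaging over translations, it suffices to prove \eqref{eq:G3} with the finite sum $\sum_Qe_Q$ on the left.

For the particles of $Q\cap B$, with mean $\bar x$, put
\[
\xi_j=\frac{x^j-\bar x}{\sqrt d\,\ell},\qquad\Sigma=\frac1n\sum_j\xi_j\otimes\xi_j,\qquad\Lambda=\frac1n\sum_j\lambda_j\le\frac{Cn_*}n .
\]
If $|\phi|\le1$ and $\int\phi\Lambda=0$, the densities $\Lambda(1+\xi_j\cdot\phi)$ are admissible replacements for these $\lambda_j$. Let $\bar y$ be the barycenter of $\Lambda$, and let $2\phi$ be the unit vector along $\Sigma(y-\bar y)$ minus its $\Lambda$-mean. Optimality gives
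\begin{equation}\label{eq:cov}
\sum_{j,l}(b_j-b_l)\cdot(x^j-x^l)=2n\sum_jb_j\cdot(x^j-\bar x)\ge n^2\ell\int|\Sigma(y-\bar y)|\Lambda(y)\,dy .
\end{equation}
Fix a small dyadic $\tau$, a large $n_\tau$, and then a large $M$. We sort the cubes into four classes.

(i) $n\le n_\tau$. These cubes contribute at most $Cn_\tau\kappa\sum_j\varrho_j^{-\sigma}$.

(ii) $n>n_\tau$, and $\Sigma$ has fewer than $q$ eigenvalues above $\tau^2$. Half of the particles then lie within $C\tau\ell$ of a $(q-1)$-plane, hence in $C\tau^{1-q}$ subcubes $Q'$ of side $\tau\ell$. By the Cauchy-Schwarz inequality, $e_Q\le C\tau^{\sigma-q+1}\sum_{Q'}e_{Q'}$. We choose $\tau$ so that these cubes contribute at most $\frac12\sum_Qe_Q$.

(iii) $n\le Mn_*\ell^{q(1-\vep)}$. These contribute at most $CM\kappa n_*^2$, since $q(1-\vep)>\sigma$.

(iv) For any other cube, the bound on $\Lambda$ shows that the integral in \eqref{eq:cov} is at least $c\tau^2(n/n_*)^{1/q}\ge c\tau^2M^{1/q}\ell^{1-\vep}$. Multiplying \eqref{eq:cov} by $\kappa\ell^{-s-2}$ and summing, we see that these cubes contribute at most $C\tau^{-2}M^{-1/q}G$.

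Taking $M$ large proves \eqref{eq:G3}.

\step{Step 3. Incompressible fields.}
For $a<b$, let $u_{ab}(x)=\zeta(2x)(x_ae_b-x_be_a)$, which is divergence-free. For $u=u_{ab}((\cdot-y)/\tau)$, put $Y_u=\sum_ju(x^j)\cdot\nabla_j$. Consider two particles $x,x'$ at distance $\varrho$. Then
\begin{equation}\label{eq:Y}
|Y_u^2W(x-x')|+|Y_u^2\g(x-x')|\le C\tau^{-1}(\tau+\varrho)^{-1}\varrho^{-s},
\end{equation}
and the left-hand side vanishes unless $y$ is within $\tau$ of $x$ or $x'$. The matrix
\[
D(h)=\sum_{a<b}\int(u_{ab}(y+h)-u_{ab}(y))^{\otimes2}dy
\]
is isotropic. So $D(h)h=\mathsf a(|h|)h$, with $0\le\mathsf a(r)\le C\min(1,r^2)$ and $\mathsf a\not\equiv0$. Writing $Y_u^2$ in divergence form gives
\[
\tau^{-d}\sum_{a<b}\int Y_u^2\g\,dy=\dv\big(D(\cdot/\tau)\nabla\g\big)=-c\varrho^{1-d}\partial_\varrho\big(\varrho^{d-2-s}\mathsf a(\varrho/\tau)\big).
\]
The integral of this expression against $\tau^{1-2\vep}d\tau$ over $(0,\infty)$ is $-c(d-s-2\vep)\varrho^{-s-2\vep}$, which is negative.

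Let $\pi(du)$ be the measure $\zeta(y)\tau^{1-2\vep-d}dy\,d\tau$ on $\{\tau<1\}$, summed over $a<b$. Suppose $\varrho\le1$. By \eqref{eq:Y}, replacing $\zeta(y)$ by $\zeta(x)$ and adding the range $\tau\ge1$ each cost $O(\varrho^{-s})$. Replacing $W$ by $\g$ costs $O(1)$. For $\varrho>1$ we use \eqref{eq:Y} directly. Hence
\begin{equation}\label{eq:Y2}
\int Y_u^2W(x-x')\,\pi(du)\le-c\varrho^{-\sigma-\vep}\one_{x\in B,\,\varrho\le1}+\frac{C\varrho^{-s}}{1+\varrho}\big(\one_{3B}(x)+\one_{3B}(x')\big).
\end{equation}
Also $\int(Y_uh)^2\pi(du)\le C(\sum_{x^j\in3B}|\nabla_jh|)^2$ for every function $h$.

\step{Step 4. Nearest neighbors.}
For dyadic $\ell\le1$ and $z$ in a maximal $\ell$-separated subset of $B$, put
\[
\chi_{z,\ell}=\min\Big(1,\Big(2-\ell\sum_j\zeta\big(\tfrac{x^j-z}{3\ell}\big)\Big)_+\Big).
\]
Then $|\nabla_j\chi_{z,\ell}|\le C$, and $n(B(z,3\ell))\le2/\ell$ on its support. Apply \eqref{eq:ibp2} to $\chi_{z,\ell}f$ and the fields $u((\cdot-z)/\ell)$. Integrate against $\pi$, multiply by $\ell^{2-\vep}$, and sum over $z$ and $\ell$.

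The right-hand sides add up to at most $C\sum_\ell\ell^{1-\vep}(\EE_{10B}[f]+n_*\|f\|^2)$. The errors in \eqref{eq:Y2} add up to at most $C\UU(10B)+C\kappa n_*^2$, by \eqref{eq:far} and
\[
\sum_{\ell\le1}\ell^{-\vep}\varrho^{-s}(1+\varrho/\ell)^{-1}\le C\min(\varrho^{-\sigma},\varrho^{-s-1}).
\]
So \eqref{eq:G1} holds for
\[
G'=\kappa\sum_{\ell,z}\chi_{z,\ell}^2\sum_{x^j\in B(z,\ell),\ \varrho_j\le\ell}\ell^\vep\varrho_j^{-\sigma-\vep}.
\]
Fix $M\ge1$, and let $x^j\in B$ have $\varrho_j$ small in terms of $M$. Choose $\ell\in[M\varrho_j,2M\varrho_j]$ and $z$ with $x^j\in B(z,\ell)$. If $\chi_{z,\ell}=1$, then $j$ contributes at least $M^\vep\kappa\varrho_j^{-\sigma}$ to $G'$. Otherwise $n(B(z,6\ell))>1/\ell$, and $j$ contributes at least $c\kappa\ell^{-1-\sigma}\ge M^\vep\kappa\varrho_j^{-\sigma}$ to $\UU(10B)$. Thus
\[
\kappa\sum_{x^j\in B}\varrho_j^{-\sigma}\le M^{-\vep}(G'+\UU(10B))+C_M\kappa n_* .
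\]
With \eqref{eq:G3}, this proves \eqref{eq:G2}.
\end{proof}

Apply the lemma with $n_*=N$ to finitely many balls of radius $\frac1{100}$ whose halves cover $\T^d$, and take $\delta$ small. We obtain, for every $N\ge2$,
\begin{equation}\label{eq:global}
\int f^2\,\UU(\T^d)\,d\mu\le C\EE[f]+CN\|f\|^2 .
\end{equation}

\subsection{Critical cubes}
Let $\gamma\in(0,\frac12)$ be a constant, to be fixed in Section~\ref{S:micro}. Let $R$ be a dyadic number with $N^\gamma\le NR^\sigma\le2^dN^\gamma$. From now on, unless specified otherwise, a \emph{cube} is a dyadic cube $Q\subset\T^d$ of side $L(Q)\in[R,1]$. A \emph{cell} is a cube of side $R$. Let $Q^*$ be the ball of radius $3dL(Q)$ around the center $z_Q$ of $Q$, and set
\[
\mathsf h(Q)=\frac{n(Q^*)}{NL(Q)^\sigma},\qquad K_0=(12d)^d .
\]
For $K\ge K_0$, we call $Q$ \emph{$K$-critical} if $\mathsf h(Q)\ge K$ and $\mathsf h\le2K$ on all strict ancestors of $Q$. In that case $n(B(z_Q,t))\le CKNt^\sigma$ for all $t\ge L(Q)$.

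\begin{prop}\label{P:Hardy}
There is $\theta_0>0$ such that, for $N$ large, all $K\ge K_0$ and all dyadic $L\ge R$ with $KL^\vep\le\theta_0$,
\[
\int f^2\sum_{Q\ K\text{-critical},\ L(Q)=L}\big(KNL^\sigma+L^\vep\UU(Q^*)\big)\,d\mu\le CL^2\EE[f]+\frac{R^2}N\|f\|^2 .
\]
\end{prop}

\begin{proof}
Fix $Q$ and take $z_Q=0$. Put $n_0=KNL^\sigma\ge N^\gamma$, $t=6dL$ and $B_j=B(0,10^jt)$. Let
\[
\EE^Q[h]=\int\sum_i(1+|x^i|/L)^{-2d}|\nabla_ih|^2d\mu .
\]

\step{Step 1. A local inequality.}
Let $C_1$ be a constant, and suppose that on the support of a test function $h$,
\begin{equation}\label{eq:supp}
n(B_0)\ge n_0/2,\qquad n(\lambda B_0)\le C_1n_0\lambda^\sigma\quad(\lambda\ge1).
\end{equation}
Fix $j_0$ and $\delta\le10^{-4d}$. Apply Lemma~\ref{L:energy} successively to $B_{j_0},B_{j_0+1},\dots$, with $n_*=C_1n_010^{j\sigma}$ for $B_j$. Once the radius exceeds $\frac1{100}$, use \eqref{eq:global}, which then carries a factor $O(L^{4d})$. Since $\kappa n_0L^{-s}\le C\theta_0$, we find
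\begin{equation}\label{eq:iter}
L^\vep\int h^2\UU(B_{j_0})\,d\mu\le C_{j_0}\big(C_\delta L^2\EE^Q[h]+(\delta+C_\delta\theta_0)\,n_0\|h\|^2\big).
\end{equation}
The field $v(x)=x\int_1^M\zeta(x/(\lambda t))\lambda^{-d-1}d\lambda$ has divergence $\zeta(x/t)-M^{-d}\zeta(x/(Mt))$. As $\sigma<d$, we can fix $M$ so that \eqref{eq:supp} implies $\sum_j\dv v(x^j)\ge n_0/4$. Take $10^{j_0}\ge4M$ and $X=(v(x^j))_j$. Then
\[
|X|^2\le CL^2n_0,\qquad|X\cdot\nabla\HH|\le CL^\vep\UU(B_{j_0})+C\theta_0n_0 .
\]
Insert these bounds in \eqref{eq:ibp1}, use \eqref{eq:iter}, and choose first $\delta$ and then $\theta_0$ small. This gives
\begin{equation}\label{eq:loc}
\int h^2\big(n_0+L^\vep\UU(Q^*)\big)d\mu\le CL^2\EE^Q[h].
\end{equation}

\step{Step 2. Cutoffs.}
Put $\tilde n_r=\sum_j\zeta(|x^j|/r)$. Let $\chi\in[0,1]$ be a product of Lipschitz cutoffs of $\tilde n_{t/2}/n_0$ and of $\sup_{\lambda\ge1}\tilde n_{\lambda t}/(n_0\lambda^\sigma)$. We choose them so that $\chi=1$ when $Q$ is $K$-critical, and so that \eqref{eq:supp} holds on the support of $\chi$ with $C_1=C_1(d)$. Then $|\nabla\chi|^2\le C/(n_0L^2)$.

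Apply \eqref{eq:loc} to $h=\chi^pf$. Since $\chi^{2p-2}\le n_0\chi^{2p}+n_0^{1-p}$,
\[
L^2\EE^Q[h]\le2L^2\EE^Q[f]+C_p\|h\|^2+C_pn_0^{-p}\|f\|^2 .
\]
For $N$ large, the middle term is absorbed by $n_0\|h\|^2$. We sum over the at most $R^{-d}$ cubes $Q$, use $\sum_Q\EE^Q\le C\EE$, and take $p$ large in terms of $\gamma$.
\end{proof}

\section{One particle in the field of the others}\label{S:one}

We pass from the diffusion of one particle to a random walk on cells, and then go up through the scales.

Fix $i$ and $x^{-i}$, and call the points $x^j$, $j\ne i$, \emph{poles}. Regard $f$ as a function of $z=x^i$, and write
\[
V=\sum_{j\ne i}w(\cdot-x^j),\qquad\m=\mu_i(\cdot|x^{-i})\propto e^{-V}dz,\qquad U=\kappa\sum_{j\ne i}|\cdot-x^j|^{-\sigma}.
\]
For a quantity $F$ that depends on $(i,x^{-i})$, put $\Sm[F]=\sum_i\int F\,d\mu$. For example, $\Sm[\int|\nabla f|^2d\m]=\EE[f]$. For a set $A$, put
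\[
f_A^2=\frac1{\m(A)}\int_Af^2d\m,\qquad\Ent_A(f^2)=\int_Af^2\log\frac{f^2}{f_A^2}\,d\m,\qquad\FF_\ell=\sum_{L(P)=\ell}\Ent_P(f^2).
\]
The symbol $\fint$ denotes a Lebesgue average.

Let $\MM(Q)$ be the maximum of $\mathsf h$ over $Q$ and its ancestors, \emph{counting only the poles}. Then $\MM(Q)\le CU$ on $Q$. We call $Q$ \emph{$K$-light} if $\MM(Q)<K$. The maximal cubes that are not $K$-light are called \emph{$K$-stopping}. They are $K$-critical wherever $x^i$ is.

For $\ell\le\frac18$, let $V_\ell\le V$ be the potential obtained by replacing $w$ with $(1-\zeta(\cdot/\ell))w$. Put $\tilde V(Q)=-\log\fint_Qe^{-V}$. We have $w\le C\kappa|x|^{-s-\vep/2}$, and $B(z_Q,t)$ contains at most $C\MM(Q)Nt^\sigma$ poles for $t\ge L(Q)$. Summation over dyadic annuli and Jensen's inequality give the following, for $L(P)=\ell$, $Q\subset P$ and $z\in P^*$:
\begin{equation}\label{eq:V}
\begin{gathered}
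V_\ell(z)\le C\MM(P),\qquad\osc_{P^*}V_\ell\le C\MM(P)\ell^{\vep/2},\\
\inf_PV_\ell\le\tilde V(Q)\le V_\ell(z)+C\MM(Q)\ell^{\vep/2}.
\end{gathered}
\end{equation}
Finally, set $\alpha=\min(\vep/4,\gamma\sigma)$ and $K_\ell=K_0\ell^{-\alpha}$. A cell is \emph{good} if it is $K_R$-light.

\subsection{From the diffusion to a walk on good cells}\label{S:micro}
With $e$ running over the coordinate vectors, define
\[
\DD=R^{-2}\sum_e\ \sum_{P,\,P+Re\text{ good}}\m(P)\,(f_P-f_{P+Re})^2 .
\]

\begin{prop}\label{P:micro}
If $\gamma$ is small enough, then
\[
\Sm[\DD]\le(1+o(1))\,\EE[f],\qquad\Sm\Big[\sum_{P\text{ good}}\Ent_P(f^2)\Big]\le o(1)\,\EE[f].
\]
Every other cell satisfies $\Ent_P(f^2)\le o(1)\int_P(|\nabla f|^2+Uf^2)\,d\m$.
\end{prop}

\begin{proof}
Let $r$ be dyadic and comparable to $N^{-1/(s+3\vep/4)}$, and let $k=N^{3\gamma}$. The numbers $R$, $r/R$ and $\kappa r^{-s-\vep/2}$ are at most $N^{-c}$. In this proof, the exponents in $N^{-c}$ and $k^C$ do not depend on $\gamma$. We fix $\gamma$ so small that each of the finitely many products $k^CN^{-c}$ below is at most $N^{-c/2}$.

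If $P$ is good, then $\MM(P)\le k$, and $B(z_P,10dR)$ contains at most $k$ poles. By \eqref{eq:V}, the normalized density $\omega_P=e^{\tilde V(P)-V}$ satisfies, on $P^*$,
\begin{equation}\label{eq:om}
\omega_P\le1+N^{-c},\qquad\omega_P\ge1-N^{-c}\ \text{ at distance at least $r$ from the poles.}
\end{equation}

\step{Step 1. Boxes.}
Surround each pole of $\bigcup_{P\text{ good}}P^*$ by a cube of side $9r$ with vertices on the grid $r\mathbb Z^d$, leaving a margin $4r$. As long as two of these cubes meet, replace them by a grid cube that contains both and whose side is the sum of their sides. By induction, all sides remain at most $9kr\ll R$. Call \emph{boxes} the final cubes that meet a good cell. They are disjoint, and every pole is at distance at least $4r$ from their boundaries. Points of good cells outside the boxes are at distance at least $4r$ from the poles.

Let $A_B$ be the inner shell of width $r$ of a box $B$, and let $c_B=\fint_{A_B}f$. Since $d\ge2$, the shell is a face-connected union of at most $k^C$ grid cubes. Its Poincar\'e constant is therefore at most $k^Cr^2$. Put $\tilde f=f$ outside the boxes, and
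\[
\tilde f=c_B+\big(1-\operatorname{dist}(\cdot,\partial B)/r\big)_+(f-c_B)\quad\text{in }B.
\]
Then
\begin{equation}\label{eq:ext}
\int_B|\nabla\tilde f|^2dz+r^{-2}\int_{A_B}(f-c_B)^2dz\le k^C\int_{A_B}|\nabla f|^2dz .
\end{equation}
For a good cell $P$, let $c_P=\fint_P\tilde f$. By \eqref{eq:om}, \eqref{eq:ext} and the Sobolev inequality, for some $p=p(d)>2$,
\begin{equation}\label{eq:sob}
\m(P)\,T_P^2\le k^CR^2\int_{P^*}|\nabla f|^2d\m,\qquad T_P:=\Big(\fint_P|\tilde f-c_P|^p\Big)^{1/p}.
\end{equation}

\step{Step 2. Leaving a box through a corridor.}
If $s>0$ and $z$ is in a box $B$, let $V'(z)=\kappa\sum_{j\ne i,\,x^j\in B}|z-x^j|^{-s}$. In all other cases let $V'(z)=0$. Since $V\ge V_R+V'-1$, we have $(1+V')\omega_P\le C$ on $P^*$. We claim that
\begin{equation}\label{eq:corr}
\Sm\Big[\int(f-\tilde f)^2(1+V')\,d\m\Big]\le k^Cr^2\,\EE[f].
\end{equation}

Fix $i$, a grid cube $B$ of diameter $\Lambda\le Ckr$, and an index set $I$. Restrict to those $x^{-i}$ for which $B$ is a box whose poles are indexed by $I$. For $z\in B$ and $t\in[0,r]$, let $T_{z,t}$ move each $x^j$, $j\in I$, to
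\[
x^j+\frac t\Lambda(x^j-z)+t\operatorname{sgn}(x_1^j-z_1)\,e_1 .
\]
This map is injective, has Jacobian at least $1$, and displaces points by at most $2r$. It multiplies the distances between these poles, and their distances to $z$, by at least $1+t/\Lambda$. Let $y\in A_B$ be obtained from $z$ by resampling $z_2$ uniformly in the top layer of $B$, of width $r$. We join $(z,x^{-i})$ to $(y,x^{-i})$ in three stages:
\begin{enumerate}
\item apply $T_{z,t}$, with $t$ going from $0$ to $r$;
\item move particle $i$ from $z$ to $y$, parallel to $e_2$;
\item apply $T_{z,t}$, with $t$ going back from $r$ to $0$.
\end{enumerate}
The potential of the poles outside $B$ oscillates on $B$ by at most $k^C(\kappa r^{-s-\vep/2}+r/R)\le1/k$. In stages (2) and (3), particle $i$ stays at distance at least $r$ from the poles. Hence $\HH$ exceeds its initial value by at most $C-ctV'(z)/\Lambda$ in stage (1), and by at most $C-V'(z)$ afterwards.

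In stage (1), the Cauchy-Schwarz inequality gives
\[
(1+V'(z))\Big(\int_0^r|\partial_tf|\,dt\Big)^2\le Ck\Lambda\int_0^re^{ctV'(z)/\Lambda}\sum_{j\in I}|\nabla_jf|^2dt .
\]
The exponential is compensated by the decrease of $\HH$. In the other stages we use the unweighted Cauchy-Schwarz inequality and $(1+V')e^{-V'}\le1$. We integrate against $\mu$ and change variables, first in $(x^j)_{j\in I}$ at fixed $z$, and then in $z$. In stage (3), the integration over $z_2$ costs a factor $\Lambda/r$. The integral of $(f(z)-f(y))^2(1+V'(z))$, averaged over $y$, is thus at most
\[
k^Cr^2\int\one\big\{\{j:x^j\in B\}=I\cup\{i\}\big\}\sum_{j\in I\cup\{i\}}|\nabla_jf|^2d\mu .
\]
Summing over $I$, $i$ and $B$ counts each term $|\nabla_jf|^2$ at most $k^C$ times. Finally, $f(y)-c_B$ and $\tilde f(z)-c_B$ are handled by \eqref{eq:om}, \eqref{eq:ext} and the bound $(1+V')\omega_P\le C$. This proves \eqref{eq:corr}.

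\step{Step 3. The discrete gradient.}
Let $a_P^2=\fint_P\tilde f^2$. By \eqref{eq:om} and $\fint_P\omega_P=1$, the function $\omega_P-1$ is bounded, and its mean absolute value on $P$ is at most $2N^{-c}$. H\"older's inequality gives
\[
\Big|\fint_P\tilde f^2\omega_P-a_P^2\Big|\le N^{-c}T_P(T_P+|c_P|).
\]
As $|c_P|\le a_P$, the square roots of the two terms on the left differ by at most $N^{-c}T_P$. By \eqref{eq:sob} and \eqref{eq:corr},
\[
\Sm\Big[R^{-2}\sum_{P\text{ good}}\m(P)(f_P-a_P)^2\Big]\le o(1)\,\EE[f].
\]
So it suffices to bound $\DD$ with $a_P$ in place of $f_P$. We have
\[
(a_P-a_{P+Re})^2\le\fint_P\Big(\int_0^R|\partial_e\tilde f(z+te)|\,dt\Big)^2dz .
\]
Split the inner integral into its parts outside and inside the boxes. By the Cauchy-Schwarz inequality and \eqref{eq:om}, the first part alone contributes at most $(1+o(1))\int|\nabla f|^2d\m$. The boxes occupy a length at most $k^Cr$ of each segment. By \eqref{eq:ext}, the second part alone contributes at most $k^C(r/R)\int|\nabla f|^2d\m$. Minkowski's inequality proves the first assertion.

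\step{Step 4. The entropy inside a cell.}
Suppose that a cell $P$ is partitioned, up to a null set, into dyadic cubes $D$ of arbitrary sides on which $\m(\cdot|D)$ has log-Sobolev constant at most $CR^2$. Since $V\ge0$, the chain rule and Jensen's inequality give
\begin{equation}\label{eq:crude}
\Ent_P(h^2)\le CR^2\int_P|\nabla h|^2d\m+\sum_D\Big(\log\frac1{|D|}+\fint_DV\Big)\int_Dh^2d\m .
\end{equation}

Let $s>0$, and take the maximal $D\subset P$ with $\osc_DV\le1$. Let $\varrho$ be the distance from $z\in D$ to the poles. The side of $D$ is at least $\min(R,c\varrho^{s+1})$, and $\varrho^{-s}\le CN(1+V(z))$. So the weight in \eqref{eq:crude} is at most $C(\log N+V)$. If $P$ is not good, then $U\ge cK_R$ on $P$. Since $V\le CU^{s/\sigma}$, the weight is then $o(U)$, as required.

If $P$ is good, the weight is at most $Ck(1+V')$. Use Rothaus' inequality, and apply \eqref{eq:crude} to $f$ minus its $\m(\cdot|P)$-mean. Since $(1+V')\omega_P\le C$, this mean may be replaced by $c_P$ at the cost of a constant factor. We get
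\[
\Ent_P(f^2)\le CR^2\int_P|\nabla f|^2d\m+Ck\int_P(f-\tilde f)^2(1+V')\,d\m+Ck\,\m(P)T_P^2 ,
\]
and we conclude by \eqref{eq:sob} and \eqref{eq:corr}.

Let $s=0$, and take the maximal $D\subset P$ such that $D^*$ contains at most $1/\kappa$ poles. On $D$, the density $e^{-V}$ is comparable to a constant times $\prod_{x^j\in D^*}|z-x^j|^\kappa$. By H\"older's inequality, this is a Muckenhoupt $A_2$ weight with a bounded constant. Such weights satisfy a scale-invariant $L^p$-$L^2$ Sobolev-Poincar\'e inequality for some $p>2$ \cite{FKS}, which implies the required log-Sobolev inequality on $D$. If $P$ is good, then $D=P$ and we are done. Otherwise, the weight in \eqref{eq:crude} is at most $C\log(1/|D|)\le C\log(N+U)=o(U)$, by the maximality of $D$.
\end{proof}

\subsection{Going up through the scales}
Let $K_0\le K\le K_R$. Call a pair $(P,P')$ of $K$-light cubes of side $\ell$, with $P'=P+\ell e$, \emph{$\delta$-flat} if there is a number $v$ with the following property: $\tilde V(Q)\ge v$ for all cubes $Q\subset P\cup P'$, and $\tilde V(Q)\le v+\delta$ for the $K$-light ones. Put
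\[
\mathcal X_{K,\ell}=\sum_{Q\ K\text{-critical},\ L(Q)<\ell}KNL(Q)^{\sigma-1}.
\]

\begin{lem}\label{L:flat}
For $\eta\in(0,1]$ and $\delta\le c\eta$,
\[
\Sm\Big[\sum_{\delta\text{-flat pairs}}\m(P)(f_P-f_{P'})^2\Big]\le(1+\eta)\ell^2\,\Sm[\DD]+C_\eta\delta^2\,\Sm[\FF_\ell]+C_\eta\int f^2\mathcal X_{K,\ell}\,d\mu .
\]
\end{lem}

\begin{proof}
Let $T\subset P\cup P'$ be the union of the segments parallel to $e$ that cross $P\cup P'$ and meet a $K$-stopping cube. Let $\tau$ be its relative volume, and put
\[
\Delta=\int_{P\cup P'}f^2(\one_T+\tau)\,d\m .
\]
If $\tau\ge c\eta$, then $\m(P)(f_P-f_{P'})^2\le C_\eta\Delta$. Assume that $\tau<c\eta$. Then $\m(P)|f_P^2-f_{P\setminus T}^2|\le C\Delta$.

Let $u$ be equal to $f_Q$ on each cell $Q$, and put $b_P^2=\fint_{P\setminus T}u^2$. The cells of $P\setminus T$ have equal masses up to a factor $e^\delta$. Hence $(f_{P\setminus T}-b_P)^2$ is at most $C\delta^2$ times the variance of $u$ under $\m(\cdot|P)$. Since $\Var(u)\le\Ent(u^2)$ for $u\ge0$,
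\[
\m(P)(f_P-b_P)^2\le C\Delta+C\delta^2\Ent_P(f^2),
\]
and likewise for $P'$. Next, $(b_P-b_{P'})^2\le\fint_{P\setminus T}(u(\cdot+\ell e)-u)^2$. This difference is a sum of $\ell/R$ increments between good cells, and each increment is used at most $\ell/R$ times in total. Therefore $\sum\m(P)(b_P-b_{P'})^2\le(1+\eta/3)\ell^2\DD$.

It remains to show that, in any configuration, the weights $\one_T(x^i)+\tau$ add up over $i$ to at most $C\mathcal X_{K,\ell}$. Suppose that $x^i\in T$. If $x^i$ lies in a stopping cube, choose that cube; otherwise choose any stopping cube on its segment. Let $L$ be the side of the chosen cube. The cube of side $L$ containing $x^i$ is stopping or light, so it holds at most $CKNL^\sigma$ particles. It is also one of the $1/L$ translates in direction $e$ of a critical cube. This bounds the sum of the $\one_T(x^i)$.

As for $\tau$, a critical cube of side $L<\ell$ adds $(L/\ell)^{d-1}$ to it for at most $CKN\ell^\sigma$ particles. We conclude with $\ell^\sigma(L/\ell)^{d-1}\le L^{\sigma-1}$.
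\end{proof}

Let $\mathcal Y$ be the sum of $\kappa\sum_{j\ne i}|x^i-x^j|^{-\sigma}$ over the particles $i$ that lie in a $K_0$-critical cube. Note that $\mathcal Y\le\UU(\T^d)$.

\begin{prop}\label{P:fine}
For every small dyadic $\ell_0$ and all $N\ge N(\ell_0)$,
\[
\Sm[\FF_{\ell_0}]\le C\ell_0^\alpha\Big(\EE[f]+\int f^2\mathcal Y\,d\mu\Big)+o(1)\|f\|^2 .
\]
\end{prop}

\begin{proof}
Proposition~\ref{P:micro} bounds $\Sm[\FF_R]$ by $o(1)(\EE[f]+\int f^2\mathcal Y\,d\mu)$. For $R\le\ell<\ell_0$, the difference $\FF_{2\ell}-\FF_\ell$ is the sum, over the cubes $P$ of side $2\ell$, of
\[
e_P=\sum_{P'\text{ child of }P}\m(P')f_{P'}^2\log(f_{P'}^2/f_P^2).
\]
We have $\MM(P')\le2^\sigma\MM(P)$. Hence \eqref{eq:V} gives
\[
\log(f_{P'}^2/f_P^2)\le\log(\m(P)/\m(P'))\le C+C\MM(P)\ell^{\vep/2}.
\]
If some child is not $K_\ell$-light, then $\MM(P)\ge2^{-\sigma}K_\ell\ge K_0$. In that case $P$ lies in a $K_0$-stopping cube, and $e_P\le C\ell^\alpha\int_Pf^2U\,d\m$.

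Otherwise, by \eqref{eq:V}, adjacent children form $\delta$-flat pairs for $K=K_\ell$ and $\delta=C\ell^{\vep/4}$. The log-Sobolev inequality on $\{0,1\}^d$ bounds $e_P$ by $C\sum\m(P')(f_{P'}-f_{P''})^2$, the sum running over these pairs. Since $K_\ell\ell^\vep\le\theta_0$, Proposition~\ref{P:Hardy} gives $\int f^2\mathcal X_{K_\ell,\ell}\,d\mu\le C\ell\,\EE[f]+N^{-1}\|f\|^2$. By Lemma~\ref{L:flat},
\[
\Sm[\FF_{2\ell}-\FF_\ell]\le C\ell\,\EE[f]+C\ell^\alpha\int f^2\mathcal Y\,d\mu+C\ell^{\vep/2}\,\Sm[\FF_{\ell_0}]+\frac CN\|f\|^2 .
\]
Sum over the $O(\log N)$ values of $\ell$, and absorb the third term.
\end{proof}

\subsection{The sharp inequality near the uniform density}

\begin{prop}\label{P:near}
For every $\eta\in(0,1)$ there is a weak neighborhood $\mathcal O$ of the Lebesgue measure such that, for $N$ large and all test functions supported in $\{\rho_x\in\mathcal O\}$,
\[
\Ent_\mu(f^2)\le(2C_0+C\eta)\,\EE[f]+o(1)\|f\|^2 .
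\]
\end{prop}

\begin{proof}
Choose a small dyadic $\ell_0$ with $\ell_0^\alpha\le\eta$, and then $\ell_1\ll\ell_0$. Choose $\mathcal O$ so that, for $N$ large, $\mathsf h<K_0$ on all cubes of side at least $\ell_1$, and $\osc V_{\ell_1}\le\ell_1^{\vep/2}$ for every $i$. A $K_0$-critical cube $Q$ then has side $L<\ell_1$. It contributes at most $\UU(Q^*)+CNL^\sigma\log(1/L)$ to $\mathcal Y$. By Proposition~\ref{P:Hardy},
\[
\int f^2(\mathcal X_{K_0,\ell_0}+\mathcal Y)\,d\mu\le C\ell_1\EE[f]+o(1)\|f\|^2 .
\]
Proposition~\ref{P:fine} now gives $\Sm[\FF_{\ell_0}]\le C\eta\,\EE[f]+o(1)\|f\|^2$.

By \eqref{eq:V}, all pairs of adjacent cubes of side $\ell_0$ are $\delta$-flat for $K=K_0$ and $\delta=C\ell_1^{\vep/2}$, with the same number $v=\min V_{\ell_1}$. In particular, their masses are $(1+O(\delta))\ell_0^d$. Chen and Sheu \cite{CS} proved that, for even $n\ge4$, the uniform measure on $\mathbb Z/n\mathbb Z$ satisfies
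\[
\Ent(a^2)\le\frac1{2\sin^2(\pi/n)}\cdot\frac1n\sum_j(a_{j+1}-a_j)^2 .
\]
Tensorization and the Holley-Stroock principle yield
\[
\Ent_\m(f^2)-\FF_{\ell_0}\le\frac{1+C\delta}{2\sin^2(\pi\ell_0)}\sum_{e}\sum_{L(P)=\ell_0}\m(P)(f_P-f_{P+\ell_0e})^2 .
\]
Apply Lemma~\ref{L:flat} and Proposition~\ref{P:micro}, with $\ell_1$ small in terms of $\eta$ and $\ell_0$. We obtain $\Sm[\Ent_\m(f^2)]\le(2C_0+C\eta)\EE[f]+o(1)\|f\|^2$. Theorem~\ref{T:AT} completes the proof.
\end{proof}

\section{The sharp inequality at the macroscopic scale}\label{S:macro}

We now drop the restriction on the support, at the price of a larger defect.

\begin{prop}\label{P:macro}
Every test function satisfies $\Ent_\mu(f^2)\le2C_0\EE[f]+o(N)\|f\|^2$.
\end{prop}

Formally, a density $\rho$ with potential $V=\Gamma W*\rho$ has Fisher information $\int|\nabla\log\rho+\nabla V|^2\rho$, and the cross term $2\int\nabla\rho\cdot\nabla V$ dominates the energy. For $s<d-2$, this computation can be done at finite $N$. For $s\ge d-2$, we carry it out in the limit, after proving enough regularity. We normalize $\|f\|=1$.

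\subsection{Sub-Coulomb interactions}
Let $s<d-2$ and $G=f\sqrt{d\mu/dx}$. As in \eqref{eq:ibp2}, $\EE[f]\ge\int|\nabla G|^2dx-\frac12\int G^2\Delta\HH\,dx$. The log-Sobolev inequality for $dx$ and \eqref{eq:stab} give
\[
\Ent_\mu(f^2)-2C_0\EE[f]\le o(N)-\kappa\int G^2\sum_{i<j}J(x^i-x^j)\,dx,\qquad J=-2C_0\Delta W-W .
\]
Let $b=(d-s)/2>1$. Then $J=\int_0^\infty(\mathsf p_t-1)\phi(t)\,dt$, with $\phi(t)=c_{d,s}(2C_0(b-1)-t)t^{b-2}$. The function $\phi$ changes sign once, from positive to negative, and $\int_0^\infty e^{-4\pi^2t}\phi\,dt>0$. For small $\tau$, it follows that $\int_\tau^\infty e^{-\lambda t}\phi\,dt>0$ for all $\lambda\ge4\pi^2$. So $J$ is bounded from below by a smooth positive definite kernel minus $\int_0^\tau\phi$. Hence $\kappa\sum_{i<j}J\ge-o(N)$, which proves Proposition~\ref{P:macro} in this case.

\subsection{A monotonicity formula}

\begin{lem}\label{L:mono}
Let $d-2\le s<d$, $s>0$ and $\delta>0$. Put $\psi(r)=(r^2+\delta^2)^{-s/2}$ and $v(x)=\psi(|x|)x$. Every compactly supported measure $\varrho\ge0$ on $\rr^d$ with finite $\g$-energy satisfies
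\[
\iint(v(x)-v(y))\cdot\nabla\g(x-y)\,d\varrho(x)\,d\varrho(y)\le0 .
\]
\end{lem}

\begin{proof}
The integrand and its mollifications are $O(|x-y|^{-s})$. We may therefore assume that $\varrho$ is smooth, and then, by continuity in $s$, that $s>d-2$. For $X=(x,t)\in\rr^{d+1}$, let $h(X)=\int|X-(y,0)|^{-s}\varrho(y)\,dy$. By \cite{CaS}, $-\dv(|t|^{s+1-d}\nabla h)=c\,\varrho\otimes\delta_0$. Test this equation against $\psi(r)X\cdot\nabla h$, where $r=|X|$. Since the weighted divergence of $\psi X$ is $(s+2)\psi+r\psi'$, we get
\[
2c\int v\cdot\nabla h\,d\varrho=-\int|t|^{s+1-d}\big((s\psi+r\psi')|\nabla h|^2-2r\psi'(\partial_rh)^2\big)dX .
\]
The left-hand side is $c$ times the double integral. The right-hand side is nonpositive, because $\psi'\le0\le s\psi+r\psi'$.
\end{proof}

\subsection{Coulomb and super-Coulomb interactions}
Let $s\ge d-2$, and let $f=f_N$ be any sequence of normalized test functions. It suffices to find a subsequence along which $\limsup(\Ent_\mu(f^2)-2C_0\EE[f])/N\le0$.

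Draw $x$ from $f^2\mu$, and draw $i$ uniformly and independently. Let $\rho_N$ be the empirical probability measure of the poles. Let $p_N$ be the conditional density of $x^i$ given $(i,x^{-i})$, and let $p_N^\ell$ be its average over the cubes of side $\ell$.

\step{Step 1. Compactness.}
By \eqref{eq:V}, $\tilde V(P)-V\le C\ell^{\vep/2}U$ on a cube $P$ of side $\ell$. Proposition~\ref{P:fine} and \eqref{eq:global} therefore give, for fixed small $\ell$ and large $N$,
\begin{equation}\label{eq:pl}
\ee H(p_N|p_N^\ell)\le C\ell^\alpha(1+\EE[f]/N).
\end{equation}
By the tensorization of entropy for the Lebesgue measure and \eqref{eq:stab},
\begin{equation}\label{eq:free}
\tfrac1N\Ent_\mu(f^2)\le\ee H(p_N^\ell|dz)+\ee H(p_N|p_N^\ell)+\tfrac1N\ee\HH+o(1).
\end{equation}
We have $H(p_N^\ell|dz)\le d\log(1/\ell)$ and $\HH\le\delta\,\UU(\T^d)+C_\delta N$. Hence $\Ent_\mu(f^2)\le C_0\EE[f]+CN$. So we may assume that $\EE[f]/N$ converges to a finite limit $\mathcal I$. Then $\ee\,\UU(\T^d)\le CN$.

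Define $\Phi_N=(\Phi_{N,e})_e\ge0$ by
\[
\Phi_{N,e}^2=R^{-d-2}\,\m(P)(f_P-f_{P+Re})^2/\m(f^2)
\]
on each cell $P$ such that $P$ and $P+Re$ are good, and by $0$ elsewhere. Proposition~\ref{P:micro} gives $\ee\|\Phi_N\|_2^2\le\mathcal I+o(1)$. For $K\in2^{\mathbb N}K_0$, call a $K$-stopping cube \emph{small} if $KL(Q)^\vep\le\theta_0$, and put
\[
\Pi_N=\sum_K\sqrt K\sum_{Q\text{ small }K\text{-stopping}}L(Q)^{d-1}.
\]
Proposition~\ref{P:Hardy} gives $\ee\Pi_N\le C$.

By \eqref{eq:pl} and Pinsker's inequality, $p_N$ is tight in $L^1$. Pass to a subsequence and apply Skorokhod's theorem to $(\rho_N,p_N,\Phi_N,\|\Phi_N\|_2,\Pi_N)$, with $\Phi_N$ viewed in $H^{-1}$. We may then assume that, almost surely, $\rho_N\to\rho$ weakly, $p_N\to p$ in $L^1$, $\Phi_N\rightharpoonup\Phi$ in $L^2$, and $\Pi_N$ is bounded. By Fatou's lemma, $\ee\|\Phi\|_2^2\le\mathcal I$.

The point $x^i$ has law $\rho_x$ given $x$, and law $p_N$ given $(i,x^{-i})$. Hence $\ee[p|\rho]=\rho$, and in particular $\rho\in L^1$. The bound on $\UU(\T^d)$ gives $\ee\iint|x-y|^{-\sigma}d\rho\,d\rho<\infty$. It also allows us to pass to the limit in pair sums whose kernel is continuous off the diagonal and $o(|x-y|^{-\sigma})$ near it. Letting $N\to\infty$ and then $\ell\to0$ in \eqref{eq:free}, we get
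\begin{equation}\label{eq:usc}
\limsup\tfrac1N\Ent_\mu(f^2)\le\ee H(p|dz)+\frac\Gamma2\,\ee\int\rho\,W*\rho .
\end{equation}
From now on, $V=\Gamma(W-\min W)*\rho\ge0$ denotes the limiting potential, which is lower semicontinuous. Constants $C_\rho$ may depend on $\rho$.

\step{Step 2. The potential is bounded on almost every line.}
For a $C^1$ vector field $v$, put
\[
\mathcal S_\rho(v)=\int\dv v\,d\rho-\frac\Gamma2\iint(v(x)-v(y))\cdot\nabla W(x-y)\,d\rho\,d\rho .
\]
Let $v_\rho$ be a finite combination of smooth fields, whose coefficients are smooth functions of finitely many Fourier coefficients of $\rho$. Apply \eqref{eq:ibp1} to $X=N^{-1}(v_{\rho_x}(x^j))_j$ and let $N\to\infty$. This gives $|\ee\mathcal S_\rho(v_\rho)|^2\le4\mathcal I\,\ee\int|v_\rho|^2d\rho$. By the Riesz representation theorem, there is almost surely $F\in L^2(\rho)$ such that $\mathcal S_\rho(v)=\int v\cdot F\,d\rho$ for all $v$.

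Let $s>0$. Take any point as the origin, and test with $v=\zeta(8x)\psi(|x|)x$, where $\psi$ is as in Lemma~\ref{L:mono}. On $B=B(0,\frac18)$ we have $\dv v\ge(d-s)\psi$. By the lemma, the contribution of $\g$ on $B\times B$ to $\mathcal S_\rho(v)$ is nonnegative. The field $v$ is Lipschitz outside $\frac12B$, uniformly in $\delta$. So all remaining terms are bounded by $C\int|v|\,d\rho+C_\rho$, and $C|v|\le\frac{d-s}2\psi\one_B+C'$. Letting $\delta\to0$, we obtain
\[
V\le C_\rho+C\,|\cdot|^{1-s}*(|F|\rho)\qquad\text{everywhere}.
\]
Thus $V$ is bounded if $0<s\le1$. It is also bounded if $s=0$, since $\rho(B(z,t))\le C_\rho t^{\sigma/2}$. If $s>1$, we use $\sup_t|z+te|^{1-s}\le C\int_0^1|z+te|^{-s}dt$. In all cases, for each coordinate vector $e$,
\begin{equation}\label{eq:major}
\sup_tV(\cdot+te)\le\mathcal V:=C_\rho+\Gamma W*\mathsf j\qquad\text{for some }0\le\mathsf j\in L^1 .
\end{equation}

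\step{Step 3. An inequality along lines.}
Consider lines parallel to $e$. Let $\mathcal B_{N,M}$ be the union of those that meet a cell which is not $M$-light. We claim that
\begin{equation}\label{eq:lines}
\lim_{M\to\infty}\limsup_{N\to\infty}|\mathcal B_{N,M}|=0 .
\end{equation}
Fix $K_1$, and take a line on which $V$ is finite. At each of its points $z$, we have $\rho(B(z,t))=o(t^s)$ as $t\to0$. So there is $K\in2^{\mathbb N}K_0$, with $K\ge K_1$, such that $\rho(\bar B(z,5dL))\le\frac12KL^\sigma$ for all dyadic $L\le1$ with $KL^\vep>\theta_0$. These are finitely many conditions. Hence, for $N$ large, every $K$-stopping cube that meets a fixed neighborhood of $z$ is small.

The line is compact, so there is $M$ such that the following holds for $N\ge M$: if the line avoids all small $K$-stopping cubes with $K\ge K_1$, then it avoids $\mathcal B_{N,M}$. By \eqref{eq:major}, this applies to almost every line. The lines that meet one of those small cubes have measure at most $\Pi_N/\sqrt{K_1}$. Letting $K_1\to\infty$ proves \eqref{eq:lines}.

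Let $\tilde V_N$ be equal to $\tilde V(P)$ on each cell $P$. Put $g_N=(p_N^Re^{\tilde V_N})^{1/2}$ and $g=(pe^V)^{1/2}$. The potentials of $\rho_N$ converge to $V$ in $L^1$, so $g_N\to g$ in measure. Between good cells, by definition,
\[
|g_N(\cdot+Re)-g_N|=R\,e^{\tilde V_N/2}\,\Phi_{N,e}.
\]
Off $\mathcal B_{N,M}$, we have $\tilde V_N\le V+o(1)$ uniformly. Indeed, use \eqref{eq:V} at a fixed scale $\ell$, for which the truncated potentials converge uniformly to a function below $V$, and then let $\ell\to0$. Now sum the increments along a segment, use the weak convergence of $\Phi_N$, and apply \eqref{eq:lines}. For every dyadic rational $t\in(0,1)$, we obtain
\begin{equation}\label{eq:path}
|g(z+te)-g(z)|\le\exp\Big(\tfrac12\sup_{[z,z+te]}V\Big)\int_0^t\Phi_e(z+t'e)\,dt'\qquad\text{for a.e. }z .
\end{equation}
By Minkowski's inequality, the same holds with $(\rho e^V)^{1/2}$ in place of $g$, and $\bar\Phi=\ee[\Phi_e^2|\rho]^{1/2}$ in place of $\Phi_e$.

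\step{Step 4. Regularity of the potential.}
We prove that
\begin{equation}\label{eq:reg}
V\in H^1,\qquad\int|\nabla V|^2\rho<\infty .
\end{equation}
We have $\LL V=\rho-1$, where $\LL=c(-\Delta)^{(d-s)/2}$. Since $d-s\le2$, the semigroup $P_\tau=e^{-\tau\LL}$ is Markovian. This implies Kato's inequality: if $u_j,\LL u_j\in L^1$ for $j\le n$, and $j(z)$ is a maximizing index at $z$, then $\LL\max_ju_j\le\sum_j\one_{j(z)=j}\LL u_j$ as distributions. Indeed, this holds pointwise for $(1-P_\tau)/\tau$ in place of $\LL$, and one lets $\tau\to0$.

Fix a dyadic $h$. Put $V^h=\sup_{0\le t\le h}V(\cdot+te)$ and $\Psi_h=\int_0^h\bar\Phi(\cdot+te)\,dt$. Let $V^{(n)}$ be the maximum of $V(\cdot+te)$ over the multiples $t\in[0,h]$ of $2^{-n}h$. By lower semicontinuity, $V^{(n)}\uparrow V^h\le\mathcal V$. By Step 3, the value of $\sqrt\rho$ at the maximizing point is at most
\[
A_n=\sqrt\rho\,e^{(V-V^{(n)})/2}+e^{(V^h-V^{(n)})/2}\Psi_h .
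\]
Kato's inequality gives
\[
1+\LL\max(V^{(n)},2\mathcal V-M)\le A_n^2\one_{\mathcal V<M}+(2\mathsf j+1)\one_{\mathcal V\ge M/2}.
\]
Let $n\to\infty$, by dominated convergence, and then $M\to\infty$. With $D=V^h-V\in L^1$ and $\theta=1-e^{-D/2}\in[0,1]$, we get
\[
\LL D\le\big(\sqrt\rho\,(1-\theta)+\Psi_h\big)^2-\rho\le\varphi:=-\rho\theta+2\sqrt\rho\,\Psi_h+\Psi_h^2 .
\]
Thus $D-P_\tau D\le\int_0^\tau P_{\tau'}\varphi\,d\tau'$. Since $\theta$ is a bounded, increasing, $1$-Lipschitz function of $D$,
\[
\int\theta\varphi\ge\limsup_{\tau\to0}\frac1\tau\int\theta\,(D-P_\tau D)\ge\limsup_{\tau\to0}\frac1\tau\int\theta\,(\theta-P_\tau\theta)\ge c\Var_{dz}(\theta).
\]
It follows that $\Var_{dz}(\theta)+\int\rho\theta^2\le C\|\Psi_h\|_2^2\le Ch^2\|\bar\Phi\|_2^2$. As $\int\min(\rho,1)>0$, we conclude that $\int(1+\rho)\theta^2\le C_\rho h^2$.

The same holds in each direction $\pm e$. For $V_M=\min(V,M)$, we have $(V_M(\cdot+he)-V_M)_+\le\min(D,M)\le C_M\theta$, so $V_M\in H^1$. Moreover $\liminf_{h\to0}\theta/h\ge\frac12(\partial_eV_M)_+$ almost everywhere. Fatou's lemma bounds $\int(1+\rho)|\nabla V_M|^2$ independently of $M$. This proves \eqref{eq:reg}.

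\step{Step 5. Conclusion.}
On almost every line, $V$ agrees almost everywhere with an absolutely continuous function. By lower semicontinuity, it lies below that function on the whole line. Hence \eqref{eq:path} shows that $g$ is absolutely continuous on almost every line, with $|\partial_eg|\le e^{V/2}\Phi_e$. For $G=\sqrt p$, this reads
\[
|\partial_eG+\tfrac12G\,\partial_eV|\le\Phi_e .
\]
By \eqref{eq:reg} and $\ee[G^2|\rho]=\rho$, we have $\ee[\|\nabla G\|_2^2|\rho]<\infty$ and $\nabla\rho=2\ee[G\nabla G|\rho]$. Consequently $\rho_M=\min(\rho,M)\in H^1$ and $|\nabla\rho||\nabla V|\in L^1$. Expanding the square,
\begin{equation}\label{eq:square}
\ee\big[\|\Phi\|_2^2\big|\rho\big]\ge\ee\big[\|\nabla G\|_2^2\big|\rho\big]+\frac12\int\nabla\rho\cdot\nabla V .
\end{equation}
Let $\lambda_k=4\pi^2|k|^2\Gamma\hat W(k)$, which equals $c|k|^{s+2-d}$ for $k\ne0$. As $0\le s+2-d<2$, the multipliers $e^{-\tau\lambda_k}$ define a Markov semigroup. Since $\rho_M$ is an increasing $1$-Lipschitz function of $\rho$, the Stroock-Varopoulos argument used in Step 4 gives
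\[
\int\nabla\rho_M\cdot\nabla V=\sum_k\lambda_k\hat\rho_M(k)\overline{\hat\rho(k)}\ge\sum_k\lambda_k|\hat\rho_M(k)|^2\ge4\pi^2\Gamma\int\rho_M\,W*\rho_M\ge0 .
\]
Let $M\to\infty$, and apply the log-Sobolev inequality of $\T^d$ to $G$ in \eqref{eq:square}. We obtain
\[
2C_0\,\mathcal I\ge\ee H(p|dz)+\Gamma\,\ee\int\rho\,W*\rho .
\]
Comparing with \eqref{eq:usc} proves Proposition~\ref{P:macro}.\qed

\section{Removing the defect: the optimal constant}\label{S:end}

\subsection{Small defects cost little}

\begin{lem}\label{L:tight}
For every $\eta>0$ there is $\delta>0$, depending only on $\eta$, with the following property. If $\Ent_\mu(f^2)\le2A\,\EE[f]+\delta\|f\|^2$ on $H^1(\mu)$, then $C_{\rm LS}(\mu)\le(1+\eta)A$.
\end{lem}

\begin{proof}
Normalize the form so that $A=1$. In this proof, $o(1)$ refers to $\delta\to0$. Jensen's inequality gives
\begin{equation}\label{eq:jensen}
\Ent_\mu(h^2)\ge\|h\|^2\log\frac1{\mu(h\ne0)}.
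\end{equation}
Hence $\mu(h\ne0)=o(1)$ implies $\|h\|^2\le o(1)\EE[h]$. Below, $g_1$ is a symmetric truncation of a function $g$ and $g_2=g-g_1$, so that $\EE[g]=\EE[g_1]+\EE[g_2]$.

Let $g$ be centered with $\|g\|=1$, and truncate it at $M=\delta^{-1/20}$. Then $\|g_2\|^2\le o(1)\EE[g]$. Apply the hypothesis to $1+tg_1$ with $t=\delta^{1/4}$. A Taylor expansion gives $\Var_\mu(g_1)\le\EE[g]+O(tM^3+\delta/t^2)$. Therefore $C_P(\mu)\le1+o(1)$.

Now let $f=1+g\ge0$, with $g$ centered. If $\|g\|^2\ge\sqrt\delta$, then $\delta\|f\|^2\le o(1)\EE[f]$ and we are done. Otherwise, truncate $g$ at $\delta^{1/8}$, so that $\|g_2\|^2\le o(1)\EE[g_2]$. For fixed $\eta'>0$ and small $\delta$,
\[
f^2\log f^2-f^2+1\le(1+\eta')\big(2g_1^2+g_2^2\log_+g_2^2\big)+C_{\eta'}g_2^2 .
\]
Indeed, the left-hand side is equivalent to $2g^2$ as $g\to0$, and to $g^2\log g^2$ as $g\to\infty$. Its integral is at least $\Ent_\mu(f^2)$. On the right-hand side, $\|g_1\|^2\le\Var_\mu(g_1)+\|g_2\|^2$. Also $\int g_2^2\log_+g_2^2\,d\mu\le\Ent_\mu(g_2^2)+\|g_2\|^2$, since $\|g_2\|\le1$. Use the Poincar\'e inequality for $g_1$ and the hypothesis for $g_2$. This gives $\Ent_\mu(f^2)\le2(1+\eta'+o(1))\EE[f]$.
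\end{proof}

\subsection{Proof of Theorem \ref{T:main}}
\step{Step 1. Upper bound for large $N$.}
Fix $\eta$, and let $\mathcal O$ be given by Proposition~\ref{P:near}. Choose a smooth function $\Theta$ of finitely many Fourier coefficients of $\rho_x$, such that $\cos\Theta$ is supported in $\mathcal O$ and $\sin\Theta$ vanishes near the Lebesgue measure. Then $|\nabla\Theta|^2\le C_\eta/N$. The functions $f_1=f\cos\Theta$ and $f_2=f\sin\Theta$ satisfy
\[
\Ent_\mu(f^2)\le\Ent_\mu(f_1^2)+\Ent_\mu(f_2^2),\qquad\EE[f_1]+\EE[f_2]\le\EE[f]+\frac{C_\eta}N\|f\|^2 .
\]
By \eqref{eq:stab} and Hoeffding's inequality, $\mu(f_2\ne0)\le e^{-c_\eta N}$. By \eqref{eq:jensen}, the defect in Proposition~\ref{P:macro} for $f_2$ is thus $o(1)\Ent_\mu(f_2^2)$. Hence $\Ent_\mu(f_2^2)\le(2C_0+o(1))\EE[f_2]$. Applying Proposition~\ref{P:near} to $f_1$, we conclude that
\[
\Ent_\mu(f^2)\le(2C_0+C\eta)\EE[f]+o(1)\|f\|^2 .
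\]
This extends to $H^1(\mu)$ by density. Since $\eta$ is arbitrary, Lemma~\ref{L:tight} gives $\limsup_NC_{\rm LS}(\mu_N)\le C_0$.

\step{Step 2. Finiteness for each $N$.}
Partition the complement of the collision set into the maximal dyadic cubes of $(\T^d)^N$ on which $\osc\HH\le1$. As in \eqref{eq:crude},
\[
\Ent_\mu(f^2)\le C_N\EE[f]+C_N\int f^2(1+\UU(\T^d))\,d\mu .
\]
By \eqref{eq:global}, this is a defective log-Sobolev inequality. It makes the squares of the functions in the unit ball of $H^1(\mu)$ uniformly integrable. By Rellich's theorem away from collisions, $H^1(\mu)$ therefore embeds compactly in $L^2(\mu)$. The complement of the collision set is connected, so $C_P(\mu_N)<\infty$. Rothaus' inequality then gives $C_{\rm LS}(\mu_N)<\infty$.

\step{Step 3. Lower bound.}
By translation invariance, $x^1$ is uniformly distributed under $\mu_N$. So $f=\cos(2\pi x_1^1)$ satisfies $\Var_\mu(f)=C_0\EE[f]$, and $C_P(\mu_N)\ge C_0$. In case of equality, $f$ would solve $\Delta f-\nabla\HH\cdot\nabla f=-4\pi^2f$ off the collision set. This would force $\nabla\HH\cdot\nabla f\equiv0$, which is false.\qed

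\begin{thebibliography}{99}

\bibitem{BGL} D. Bakry, I. Gentil and M. Ledoux, \emph{Analysis and Geometry of Markov Diffusion Operators}, Springer, 2014.

\bibitem{BM} S. Becker and A. Menegaki, Spectral gaps for mean-field Coulomb gases, arXiv:2608.21215.

\bibitem{BoGL} S. Bobkov, I. Gentil and M. Ledoux, Hypercontractivity of Hamilton-Jacobi equations, \emph{J. Math. Pures Appl.} 80 (2001).

\bibitem{CaS} L. Caffarelli and L. Silvestre, An extension problem related to the fractional Laplacian, \emph{Comm. Partial Differential Equations} 32 (2007).

\bibitem{CS} G.-Y. Chen and Y.-C. Sheu, On the log-Sobolev constant for the simple random walk on the $n$-cycle: the even cases, \emph{J. Funct. Anal.} 202 (2003).

\bibitem{CLV} Z. Chen, K. Liu and E. Vigoda, Optimal mixing of Glauber dynamics: entropy factorization via high-dimensional expansion, \emph{Proc. STOC} 2021.

\bibitem{DGPS} M. G. Delgadino, R. S. Gvalani, G. A. Pavliotis and S. A. Smith, Phase transitions, logarithmic Sobolev inequalities, and uniform-in-time propagation of chaos for weakly interacting diffusions, \emph{Comm. Math. Phys.} 401 (2023).

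\bibitem{DGR2} M. G. Delgadino, R. S. Gvalani and M. Rosenzweig, Sharp mean-field estimates for diffusive log/Riesz gases in the Hilbert-Schmidt regime, arXiv:2609.02743.

\bibitem{DGR1} M. G. Delgadino, R. S. Gvalani and M. Rosenzweig, The mean-field limit of the log Sobolev constant, arXiv:2612.41399.

\bibitem{Due} M. Duerinckx, Mean-field limits for some Riesz interaction gradient flows, \emph{SIAM J. Math. Anal.} 48 (2016).

\bibitem{FKS} E. Fabes, C. Kenig and R. Serapioni, The local regularity of solutions of degenerate elliptic equations, \emph{Comm. Partial Differential Equations} 7 (1982).

\bibitem{GGM} L. Galeati, F. Grotto and M. Maurelli, Anomalous regularization in Kraichnan's passive scalar model, arXiv:2407.16668.

\bibitem{GLWY} A. Guillin, C. L\'eonard, L. Wu and N. Yao, Transportation-information inequalities for Markov processes, \emph{Probab. Theory Related Fields} 144 (2009).

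\bibitem{GLNW} A. Guillin, W. Liu, B. Nectoux and L. Wu, From one particle to $N$ particles: uniform transport-information and log-Sobolev inequalities for Coulomb gases on the torus, arXiv:2610.35350.

\bibitem{GLWZ} A. Guillin, W. Liu, L. Wu and C. Zhang, Uniform Poincar\'e and logarithmic Sobolev inequalities for mean field particle systems, \emph{Ann. Appl. Probab.} 32 (2022).

\bibitem{Opp} I. Oppenheim, Local spectral expansion approach to high dimensional expanders, part I: descent of spectral gaps, \emph{Discrete Comput. Geom.} 59 (2018).

\bibitem{OV} F. Otto and C. Villani, Generalization of an inequality by Talagrand and links with the logarithmic Sobolev inequality, \emph{J. Funct. Anal.} 173 (2000).

\bibitem{Ros} M. Rosenzweig, Uniform logarithmic Sobolev inequalities for the 2D Coulomb gas at the diffusive temperature scale, arXiv:2608.24863.

\bibitem{Ser} S. Serfaty, Lectures on Coulomb and Riesz gases, arXiv:2407.21194.

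\bibitem{Serre} D. Serre, Divergence-free positive symmetric tensors and fluid dynamics, \emph{Ann. Inst. H. Poincar\'e Anal. Non Lin\'eaire} 35 (2018).

\bibitem{Wang} S. Wang, Uniform log-Sobolev inequalities for mean field particles with flat-convex energy, arXiv:2408.03283.

\bibitem{WZ} Z. Wang and X. Zhao, Uniform partition-function estimates for Coulomb modulated energy at all positive temperatures, arXiv:2609.00867.

\end{thebibliography}

\end{document}
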